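\documentclass[12pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\Oc}{{\cal O}}
\def\<{\langle}
\def\>{\rangle}
\def\proof{\noindent{\it Proof: }}
\def\qed{\hfill$\Box$\vspace{2ex}}
\newcommand{\sect}[2]{\vspace{3ex}\noindent{\bf\large \S #1 #2}\vspace{3ex}}
\begin{document}

\title{A topological bound for the codimension\\ of closed hyperbolic submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that for every $n\geq 5$ there are closed hyperbolic $n$-manifolds
with no isometric immersion into $\R^{2n}$, in contrast with hyperbolic
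space itself and with closed surfaces. Our examples require an ambient
dimension of about $5n/2$, and they do so for every metric of negative
curvature. We first turn Otsuki's lemma into a vanishing theorem for certain
polynomials in the Pontryagin classes of a negatively curved submanifold.
Then we construct arithmetic hyperbolic manifolds on which these classes are
nonzero modulo a large prime in the highest possible degree. A similar bound
follows for all closed complex hyperbolic manifolds.
\end{abstract}

Cartan \cite{ca} showed that $2n-1$ is the least dimension of a Euclidean
space that contains pieces of the hyperbolic space $\Hy^n$. Through the work
of Chern and Kuiper \cite{ck} and Otsuki \cite{ot}, this lower bound was
extended to all metrics of negative sectional curvature, and raised to $2n$
for closed manifolds. Two recent results point to $2n$ as the natural
dimension for the global problem. Every closed Riemannian surface has a
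smooth isometric immersion into $\R^4$ \cite{oa}, which in particular answers
a question of Gromov \cite{g1} on the hyperbolic plane. Moreover,
Guimar\~aes \cite{gu} has found a smooth isometric immersion of $\Hy^n$ into
$\R^{2n}$ for every $n$, a step towards Gromov's conjecture \cite{g2} that
$\Hy^n$ embeds in $\R^{2n}$ properly and analytically.

These results leave open whether every closed hyperbolic $n$-manifold can be
isometrically immersed in $\R^{2n}$. The nonimmersion theorems of Xavier
\cite{xa} and Nikolayevsky \cite{ni} for quotients of $\Hy^n$ do not reach
this case. They rely on the flatness of the normal bundle, which is automatic
only in $\R^{2n-1}$. To our knowledge, no lower bound beyond $2n$ has been
proved for any manifold of constant curvature. We answer the question in the
negative for all $n\geq 5$, and show that the defect grows linearly with $n$.

\begin{theorem}\label{main}
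For every $n\geq 5$ there are infinitely many closed orientable hyperbolic
manifolds $M^n$ with the following property. If $M^n$, endowed with its
hyperbolic metric or with any other metric of negative sectional curvature,
admits an isometric immersion into $\R^N$, then
$$
N\geq 2n-1+2\left\lfloor\frac{n-1}{4}\right\rfloor .
$$
In particular, $M^n$ has no isometric immersion into $\R^{2n}$.
\end{theorem}

The obstruction behind this result is topological. Take cohomology with
coefficients in a field $F$ of characteristic other than two. Let
$1+\bar p_1+\bar p_2+\cdots$ be the inverse of the total Pontryagin class of
$M$, and set
\begin{equation}\label{theta}
\theta_j(M)=\sum_{i=0}^j4^i\,\bar p_i\,\bar p_{j-i}\in H^{4j}(M;F).
\end{equation}
For instance, $\theta_0=1$ and $\theta_1=-5p_1$. We denote by $Q^N_c$ the
complete simply connected space form of curvature $c$.

\begin{theorem}\label{obst}
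Let $f\colon M^n\to Q_c^N$ be an isometric immersion of a Riemannian
manifold whose sectional curvatures are all less than $c$. If
$\theta_j(M)\neq 0$, then
$$
N\geq 2n-1+2j.
$$
\end{theorem}

For $j=0$ this is Otsuki's inequality. We start from the proof of Otsuki's
lemma by complexification, which is attributed to Springer in \cite{kn}, and
apply it in all tangent spaces at once by means of an Euler class on a
projective bundle. The theorem applies directly to closed complex hyperbolic
manifolds (see Corollary \ref{complex}).

Real hyperbolic manifolds are harder to handle. Their Pontryagin classes are
torsion, and by a theorem of Sullivan \cite{su} they vanish in a finite
cover of any closed example. Closed orientable examples with nontrivial
Stiefel--Whitney classes were given in \cite{mrs} and \cite{ch}, but Theorem
\ref{obst} does not see the prime two. Thus we need torsion of odd order in
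high degree. As in \cite{krs} and \cite{ch}, we raise the dimension by
successive totally geodesic embeddings of arithmetic manifolds, twisting the
normal bundles as in the latter paper. At each step we also embed a
hypersurface with $q$ sheets meeting along the previous manifold. It is a
cycle modulo $q$ on which the characteristic classes can be evaluated
(see Proposition \ref{book}).

The cases $n=3,4$ of the question remain open, and we do not know whether the
coefficient $5/2$ in Theorem \ref{main} is optimal.

\sect{1}{Preliminaries.}

Manifolds are connected, and manifolds and immersions are smooth. Formula
(\ref{theta}) defines classes $\theta_j(E)$ for any real vector bundle $E$,
and we write $\Theta(E)=\sum_j\theta_j(E)$ and $\Theta(M)=\Theta(TM)$. Since
$2$ is invertible in $F$, the total Pontryagin class is multiplicative
\cite{ms}. Hence
$$
\Theta(E\oplus E')=\Theta(E)\,\Theta(E').
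$$
For an oriented plane bundle $E$ with Euler class $y$ we have
$\Theta(E)=\vartheta(y)$, where
\begin{equation}\label{vt}
\vartheta(y)=\frac{1}{(1+y^2)(1+4y^2)}=1-5y^2+21y^4-\cdots .
\end{equation}

Now let $F=\F_q$ for an odd prime $q$, and set $\zeta=e^{2\pi i/q}$. The
Bockstein operators associated to
$0\to\Z/q\to\Z/q^2\to\Z/q\to 0$, in both homology and cohomology, are denoted
by $\beta$. They satisfy $\<\beta u,z\>=\pm\<u,\beta z\>$. In cohomology,
$\beta$ is a derivation of square zero that annihilates the reductions of
integral classes, in particular the $\theta_j$. Therefore
\begin{equation}\label{bock}
\<v\,\beta u,z\>=\pm\<v\,u,\beta z\>\quad\mbox{whenever}\quad\beta v=0.
\end{equation}
We regard $\chi\in H^1(X;\F_q)$ as a homomorphism $\pi_1X\to\F_q$, and denote
by $L_\chi$ the flat plane bundle with holonomy $\zeta^\chi$. Its Euler class
reduces to $\pm\beta\chi$, so that $\Theta(L_\chi)=\vartheta(\beta\chi)$.

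We will also use the following standard fact.

\begin{lemma}\label{broken}
Given $0<\omega<\pi/2$, there are $\ell,\epsilon>0$ with the following
property. Suppose that a broken geodesic in a hyperbolic space has all its
angles at least $2\omega$, and that all its segments, except possibly the
first and the last, are longer than $\ell$. Then the distance between its
endpoints is at least $\epsilon$ times its length.
\end{lemma}

\proof Consider a triangle $xyz$ whose angle $\hat y$ is at least $\omega$.
By the law of cosines there are $\epsilon_0,c>0$, depending only on $\omega$,
such that
\begin{equation}\label{tri}
|xz|\geq\epsilon_0(|xy|+|yz|)\quad\mbox{and}\quad|xz|\geq|xy|+|yz|-c.
\end{equation}
The dual law of cosines gives $\sin\hat y\,\sin\hat z\,\cosh|yz|\leq 2$.
Choose $\ell\geq 2c$ with $\sin^2\omega\cosh\ell>2$. Since
$\hat y+\hat z\leq\pi$, we get $\hat z\leq\omega$ whenever $|yz|>\ell$.

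Let $x_0,\ldots,x_s$ be the vertices of the broken geodesic. By induction on
$i$, the angle at $x_i$ between $x_0$ and $x_{i+1}$ is at least $\omega$ for
$1\leq i\leq s-1$. The second inequality in (\ref{tri}) then yields
$|x_0x_{i+1}|\geq|x_0x_i|+|x_ix_{i+1}|/2$ for $1\leq i\leq s-2$, and the first
one takes care of the last segment.\qed

\sect{2}{The obstruction.}

In this section we prove Theorem \ref{obst} and derive its first
consequences.\vspace{1ex}

\noindent{\it Proof of Theorem \ref{obst}:} Consider the complex vector
bundles
$$
T=TM\otimes\C\quad\mbox{and}\quad W=(T^\perp M\oplus\R)\otimes\C,
$$
of ranks $n$ and $r=N-n+1$. Extend the metric and the second fundamental form
$\alpha$ of $f$ to complex bilinear forms, and define $\sigma\colon T\to W$ by
$$
\sigma(Z)=(\alpha(Z,Z),\<Z,Z\>).
$$
We claim that $\sigma(Z)\neq 0$ for $Z\neq 0$. Otherwise, after scaling we may
write $Z=X+iY$ with $X,Y$ orthonormal, $\alpha(X,X)=\alpha(Y,Y)$ and
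$\alpha(X,Y)=0$. Then the Gauss equation gives
$K(X,Y)=c+|\alpha(X,X)|^2\geq c$, against our assumption.

Let $\pi\colon P\to M$ be the bundle of complex lines in $T$, let $\lambda$ be
the tautological line bundle over $P$, and set $h=c_1(\lambda^*)$. By the
claim, $\sigma$ defines a nowhere vanishing section of
$\pi^*W\otimes\lambda^*\otimes\lambda^*$. Hence the top Chern class of this
bundle is zero, that is,
\begin{equation}\label{top}
\sum_{i=0}^r(2h)^{r-i}\,\pi^*c_i(W)=0.
\end{equation}
Denote by $\bar c_m$ the components of $c(T)^{-1}$, with $\bar c_m=0$ for
$m<0$. Integration along the fibers of $\pi$ satisfies
$\pi_*(h^{n-1+m})=\bar c_m$. Moreover, $Q_c^N$ is stably parallelizable, so
$T\oplus W$ is stably trivial and $c_i(W)=\bar c_i$.

Suppose that $N<2n-1+2j$, so that $s=n-1+2j-r\geq 0$. Multiplying
(\ref{top}) by $h^s$ and applying $\pi_*$, we obtain
$$
\sum_{i=0}^{2j}2^{r-i}\,\bar c_i\,\bar c_{2j-i}=0.
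$$
With coefficients in $F$ the odd Chern classes of $T$ vanish, and thus
$\bar c_{2i+1}=0$ and $\bar c_{2i}=(-1)^i\bar p_i$. The preceding equation
becomes $(-1)^j2^{r-2j}\theta_j(M)=0$, a contradiction.\qed

\begin{corollary}\label{complex}
Let $f\colon M^n\to\R^N$ be an isometric immersion of a manifold of negative
sectional curvature.
\begin{itemize}
\item[$(i)$] If $N\leq 2n$, then all real Pontryagin classes of $M^n$ of
positive degree vanish.
\item[$(ii)$] If $M^n$ is diffeomorphic to a closed complex hyperbolic
manifold, then $N\geq 2n-1+2\lfloor n/4\rfloor$.
\end{itemize}
\end{corollary}

\proof Take $F=\R$. In case $(i)$ we have $\theta_j(M)=0$ for all $j\geq 1$.
If $\bar p_i=0$ for $0<i<j$, then $\theta_j(M)=(1+4^j)\bar p_j$, and the
assertion follows by induction.

In case $(ii)$ write $n=2m$. The total real Chern class of the complex
hyperbolic structure is $(1+\kappa)^{m+1}$, where $\kappa$ is a nonzero
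multiple of the K\"ahler class. Hence $\Theta(M)=\vartheta(\kappa)^{m+1}$. By
(\ref{vt}), the coefficient of $y^{2j}$ in $\vartheta(y)^{m+1}$ is a nonzero
integer of sign $(-1)^j$. Since $\kappa^m\neq 0$, we have $\theta_j(M)\neq 0$
for $2j\leq m$.\qed

\begin{remark}{\em
For the standard lens space $M^{2m+1}$ with fundamental group $\Z/q$, the
bundle $TM\oplus\R$ is a sum of $m+1$ copies of $L_\chi$, and
$(\beta\chi)^m\neq 0$. Thus, if the prime $q$ is large, the inequality in
Theorem \ref{main} also holds for its isometric immersions into spheres
of larger curvature.}
\end{remark}

\sect{3}{Arithmetic hyperbolic manifolds.}

From now on we fix a prime $q\geq 7$, and homology and cohomology have
coefficients in $\F_q$. Let $\Oc=\Z[\zeta+\bar\zeta]$ be the ring of integers
of the totally real field $k=\mathbb{Q}(\zeta+\bar\zeta)$.

We call a free $\Oc$-module $\Lambda$ of rank $d+1$ {\em admissible\/} if it
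carries a $k$-valued quadratic form of signature $(d,1)$ whose other Galois
conjugates are positive definite. Such modules exist for every $d\geq 1$. If
$\Lambda$ is admissible, then so are the orthogonal sums $\Lambda\oplus\Oc$
and $\Lambda\oplus\Z[\zeta]$, where the second summands carry the form
$|z|^2$.

Let $G(\Lambda)$ be the group of isometries of $\Lambda$ that lie in
$SO_0(d,1)$. Since $k\neq\mathbb{Q}$, it is a cocompact lattice \cite{bo}. By
a {\em standard manifold\/} we mean a quotient $\Hy^d/\Gamma$, where $\Gamma$
is a torsion free subgroup of finite index in some $G(\Lambda)$. Standard
manifolds are closed and oriented, and those of dimension one are circles.

A subgroup of $G(\Lambda)$ is {\em convex cocompact\/} if it is finitely
generated and its orbit maps into $\Hy^d$ are quasi-isometric embeddings.
This is the same as being quasiconvex in $G(\Lambda)$. We need the following
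known results for $d\geq 2$.
\begin{itemize}
\item[$(a)$] The group $G(\Lambda)$ is word hyperbolic and virtually compact
special \cite{bhw}, \cite{hw2}.
\item[$(b)$] A quasiconvex subgroup of such a group is separable, that is, an
intersection of subgroups of finite index. It is also virtually compact
special \cite{hw1}.
\item[$(c)$] A virtually compact special group is good in the sense of Serre:
with coefficients in any finite module, it has the same cohomology as its
profinite completion \cite{mz}, \cite{sc}.
\end{itemize}

\begin{lemma}\label{sep}
Let $d\geq 2$ and let $\Delta\subset G(\Lambda)$ be torsion free and convex
cocompact. Let $C\subset\Hy^d$ be a closed $\Delta$-invariant set with
$C/\Delta$ compact. Then $\Delta$ is contained in a torsion free subgroup
$\Gamma$ of finite index in $G(\Lambda)$ such that
$\gamma C\cap C=\emptyset$ for all $\gamma\in\Gamma\setminus\Delta$.
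\end{lemma}

\proof Let $\hat G$ be the profinite completion of $G=G(\Lambda)$ and let
$\bar\Delta$ be the closure of $\Delta$ in $\hat G$. By $(b)$, all subgroups
of finite index in $\Delta$ are separable in $G$. Hence
$\bar\Delta\cap G=\Delta$, and $\bar\Delta$ is the profinite completion of
$\Delta$. As $\Delta$ acts freely on $\Hy^d$, it has finite cohomological
dimension. By $(c)$ the same holds for $\bar\Delta$, which is therefore
torsion free \cite{se}.

The elements $\gamma\in G\setminus\Delta$ with $\gamma C\cap C\neq\emptyset$
form finitely many double cosets $\Delta\gamma_i\Delta$. Also, $G$ has
finitely many conjugacy classes of elements of finite order. Let
$Z\subset\hat G$ consist of the $\gamma_i$ and of all conjugates in $\hat G$
of the nontrivial elements of finite order of $G$. Then $Z$ is compact and
disjoint from $\bar\Delta$. Thus it is disjoint from $\bar\Delta U$ for some
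open normal subgroup $U$ of $\hat G$, and we take
$\Gamma=G\cap\bar\Delta U$.\qed

\sect{4}{The branched hypersurface.}

The next result is the inductive step in the construction of our examples.
The polyhedron $Y$ in its statement contains a copy $M_+$ of $M$ and possibly
a second copy $M_-$, disjoint from the first. If there is no second copy, all
terms and assertions involving $M_-$ are to be omitted.

\begin{proposition}\label{book}
Let $M^d$, $d\geq 1$, be a standard manifold and let $0\neq\chi\in H^1(M)$.
Then there are a compact polyhedron $Y\supset M_+\cup M_-$, classes
$[Y]\in H_{d+1}(Y)$ and $\chi_+\in H^1(Y)$, and for each $a\in\F_q^*$ an
embedding of $Y$ into a standard manifold $M_a$ of dimension $d+2$, such
that:
\begin{itemize}
\item[$(i)$] $\beta[Y]=\pm[M_+]\pm[M_-]$, and $\chi_+$ restricts to $\chi$ on
$M_+$ and to zero on $M_-$.
\item[$(ii)$] $TM_a$ restricts to $TM\oplus L_{a\chi}$ on $M_+$ and to
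$TM\oplus L_\chi$ on $M_-$.
\item[$(iii)$] $\Theta(M_a)\,\vartheta(\beta\chi_+)
=\Theta(M_1)\,\vartheta(a\beta\chi_+)$ in $H^*(Y)$.
\item[$(iv)$] The Poincar\'e dual $x_a\in H^1(M_a)$ of $[Y]$ restricts to
$\pm a\chi$ on $M_+$ and to $\pm\chi$ on $M_-$.
\end{itemize}
\end{proposition}

\proof Write $M=\Hy^d/\Gamma$ with $\Gamma\subset G(\Lambda)$. Set
$\Gamma_0=\ker\chi$ and $\Lambda'=\Lambda\oplus\Z[\zeta]$. In
$\R^{d+2,1}=\R^{d,1}\oplus\C$, with coordinate $z$ on the second factor, the
equations $z=0$ and $\mbox{Im}\,z=0$ define totally geodesic subspaces
$$
S=\Hy^d\subset P=\Hy^{d+1}\subset\Hy^{d+2}.
$$
We let $G(\Lambda\oplus\Oc)$ act on $\R^{d+2,1}$ by fixing the line $i\R$. It
preserves $\Lambda''=\Lambda\oplus\Oc\oplus\Oc(\zeta-\bar\zeta)$, and
$\Lambda''\subset\Lambda'\subset\frac12\Lambda''$. Hence its intersection
with $G(\Lambda')$ has finite index in it, and this intersection contains
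$\Gamma_0$.

We first construct $Y$. Let $\ell$ be given by Lemma \ref{broken} for
$\omega=\pi/q$. Apply Lemma \ref{sep} to
$\Gamma_0\subset G(\Lambda\oplus\Oc)$ and the closed $\ell$-neighborhood of
$S$ in $P$, and intersect the resulting subgroup with $G(\Lambda')$. We obtain
a group $\Gamma_1\subset G(\Lambda')$ acting freely and cocompactly on $P$.
The stabilizer of $S$ in $\Gamma_1$ is $\Gamma_0$, and distinct translates of
$S$ are more than $\ell$ apart. Thus the $q$-fold cover $\hat M=S/\Gamma_0$ of
$M$ is a two-sided embedded hypersurface of the closed oriented manifold
$P/\Gamma_1$.

Cut $P/\Gamma_1$ along $\hat M$, and let $B$ be the component that contains
the side $\mbox{Re}\,z>0$. Then $B=\tilde B/\Gamma_B$, where
$\Gamma_B\subset\Gamma_1$ and $\tilde B\subset P$ is a convex set bounded by
$S$ and other translates of $S$. The boundary of $B$ consists of one or two
copies of $\hat M$. The first is $S/\Gamma_0$. The second, if present, is
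$tS/t\Gamma_0t^{-1}$ for some $t\in\Gamma_1$. Let $Y$ be obtained from $B$ by
attaching its boundary components to copies $M_+$ and $M_-$ of $M$ by means of
the covering map $\hat M\to M$.

The fundamental chain of $B$ has boundary $\pm q[M_+]\pm q[M_-]$ in $Y$.
Therefore it defines a class $[Y]$ modulo $q$, with $\beta[Y]$ as in $(i)$.
The group $\pi_1Y$ is the amalgam of $\Gamma_B$ with copies $\Gamma_+$ and
$\Gamma_-$ of $\Gamma$, each of them joined to $\Gamma_B$ along its subgroup
$\Gamma_0$. In particular, it is torsion free. We define $\chi_+$ to be $\chi$
on $\Gamma_+$ and zero on $\Gamma_B$ and $\Gamma_-$. This proves $(i)$.

Next we construct $M_a$. Define $\rho_a\colon\pi_1Y\to G(\Lambda')$ to be the
inclusion on $\Gamma_B$ and
$$
\rho_a(\gamma)=(\gamma,\zeta^{a\chi(\gamma)})\;\;\mbox{on}\;\;\Gamma_+,\qquad
\rho_a(\gamma)=t\,(\gamma,\zeta^{\chi(\gamma)})\,t^{-1}\;\;\mbox{on}\;\;\Gamma_-.
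$$
These definitions agree on the amalgamated subgroups. The universal cover
$\tilde Y$ is a union of translates of $\tilde B$, which we call {\em pages}.
They are glued in the pattern of a tree along their boundary components, the
{\em bindings}, with $q$ pages at each binding. The inclusion of $\tilde B$
extends to a $\rho_a$-equivariant map $D\colon\tilde Y\to\Hy^{d+2}$. It is
isometric on each page, and it takes the pages at a binding into $q$
half-hyperplanes with consecutive angles $2\pi/q$.

We claim that $D$ is a bi-Lipschitz embedding for the path metric of
$\tilde Y$. Given two points, consider the bindings that separate them. Among
the broken geodesics that join the points and have one vertex on each of these
bindings, choose one of least length. Its segments, other than the first and
the last, are longer than $\ell$. At a vertex of its image under $D$, the
first variation formula shows that the unit vectors along the two adjacent
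segments have the form $\tau+\nu_1$ and $-\tau+\nu_2$. Here $\tau$ is tangent
to the binding, while $\nu_1$ and $\nu_2$ are normal to it and point into
different pages. Hence
$$
\<\tau+\nu_1,-\tau+\nu_2\>\leq|\nu_1|\,|\nu_2|\cos(2\pi/q)\leq\cos(2\pi/q),
$$
and the claim follows from Lemma \ref{broken}.

By the claim, $\rho_a$ is injective and its image is convex cocompact. Lemma
\ref{sep}, applied to this image and $C=D(\tilde Y)$, yields a standard
manifold $M_a$ in which $Y$ embeds. The submanifolds $M_+$ and $M_-$ are
totally geodesic in $M_a$, with normal holonomies $\zeta^{a\chi}$ and
$\zeta^\chi$. This gives $(ii)$.

To prove $(iii)$, notice that the restriction of $TM_a\oplus\R$ to $Y$ is the
flat bundle associated to $\rho_a$. Compare the representations
$$
\rho_a\oplus\zeta^{\chi_+}\quad\mbox{and}\quad\rho_1\oplus\zeta^{a\chi_+}
$$
of $\pi_1Y$ on $\R^{d,1}\oplus\C\oplus\C$. They coincide on $\Gamma_B$ and
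$\Gamma_-$. On $\Gamma_+$ they are conjugate by the element $g\in SO(4)$ that
interchanges the last two factors. The group $SO(4)$ centralizes
$\Gamma_0\subset\Gamma_+$, so we may bend as in \cite{jm}. Namely, we
conjugate the restriction to $\Gamma_+$ along a path in $SO(4)$ from the
identity to $g$, and leave the other factors unchanged. This joins the two
representations by a path of representations. Hence the associated vector
bundles are isomorphic, and $(iii)$ follows.

Finally, the value of $x_a$ on a loop is its intersection number with $Y$.
Near $M_+$ the polyhedron $Y$ consists locally of $q$ sheets, which divide
each normal disk into $q$ sectors. The orientation of $B$ induces the same
orientation of $M_+$ from all sheets, and so it coorients all of them in the
same sense of rotation. Push a loop $\gamma$ in $M_+$ off $Y$ along a parallel
normal field that lies between two sheets. The resulting path ends
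$\pm a\chi(\gamma)$ sectors away from where it started, and we close it by
crossing that many sheets. Thus $x_a$ restricts to $\pm a\chi$ on $M_+$. The
argument for $M_-$ is the same.\qed

\sect{5}{Hyperbolic manifolds that require large codimension.}

We now apply Proposition \ref{book} twice in order to pass from $\theta_j$ to
$\theta_{j+1}$. The first application produces a class with nonzero
self-linking, and the second one turns it into a characteristic class.

\begin{proposition}\label{examples}
For every $j\geq 0$ with $4j<q$ there is a standard manifold $M^{4j+1}$ such
that $\theta_j(M)\neq 0$ in $H^{4j}(M;\F_q)$.
\end{proposition}

\proof For $j=0$ take a circle. Suppose that $M^{4j+1}$ is as in the statement
and that $4j+4<q$. By Poincar\'e duality there is $\chi\in H^1(M)$ with
$\<\theta_j(M)\chi,[M]\>\neq 0$. The expression
$$
A(a)=a\,\<\Theta(M)\,\vartheta(a\beta\chi)\,\chi,[M]\>
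$$
is a polynomial in $a$ of degree at most $2j+1$, whose linear coefficient is
nonzero. Apply Proposition \ref{book} to $M$ and $\chi$. Using (\ref{bock})
and parts $(i)$, $(ii)$ and $(iv)$, we obtain
\begin{eqnarray*}
\<\theta_j(M_a)\,x_a\,\beta x_a,[M_a]\>
\!\!\!&=&\!\!\!\pm\<\theta_j(M_a)\,\beta x_a,[Y]\>\\
\!\!\!&=&\!\!\!\pm\<\theta_j(M_a)\,x_a,\beta[Y]\>
\;=\;\pm A(a)\pm\delta A(1),
\end{eqnarray*}
where $\delta=1$ if $M_-$ is present and $\delta=0$ otherwise. The polynomial
$A(a)^2-\delta A(1)^2$ is nonconstant and has degree at most $4j+2<q-1$, so it
is nonzero at some $a\in\F_q^*$. For this value, the standard manifold
$M'=M_a$ of dimension $4j+3$ and the class $\chi'=x_a$ satisfy
\begin{equation}\label{link}
\<\theta_j(M')\,\chi'\,\beta\chi',[M']\>\neq 0.
\end{equation}

Now apply Proposition \ref{book} to $M'$ and $\chi'$. We get a polyhedron
$Y'$, a class $\chi'_+$, and standard manifolds $M'_b$ of dimension $4j+5$ for
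$b\in\F_q^*$. Set $y=\beta\chi'_+$. By $(iii)$, in $H^*(Y')$ we have
$$
\Theta(M'_b)=\Xi\,\vartheta(by),\quad\mbox{where}\quad
\Xi=\Theta(M'_1)\,\vartheta(y)^{-1}.
$$
The class $\Xi$ does not depend on $b$ and satisfies $\beta\,\Xi=0$. By $(i)$
and $(ii)$, it restricts to $\Theta(M')$ on $M'_+$. It follows that
$$
\<\theta_{j+1}(M'_b),[Y']\>=\<\Xi\,\vartheta(by),[Y']\>
$$
is a polynomial in $b$ of degree at most $2j+2<q-1$. By (\ref{vt}),
(\ref{bock}) and $(i)$, its coefficient of $b^2$ is
$$
-5\<\Xi\,y^2,[Y']\>=\pm 5\<\Xi\,y\,\chi'_+,\beta[Y']\>
=\pm 5\<\theta_j(M')\,\chi'\,\beta\chi',[M']\>.
$$
This is nonzero by (\ref{link}), because $q\neq 5$. Therefore
$\theta_{j+1}(M'_b)\neq 0$ for some $b\in\F_q^*$.\qed

\noindent{\it Proof of Theorem \ref{main}:} Set $j=\lfloor(n-1)/4\rfloor$ and
take any prime $q>n$, so that $q\geq 7$. Let $\Hy^{4j+1}/\Gamma$, with
$\Gamma\subset G(\Lambda)$, be given by Proposition \ref{examples}. Regard
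$\Gamma$ as a convex cocompact subgroup of $G(\Lambda\oplus\Oc^{\,n-4j-1})$
that acts trivially on the second summand. By Lemma \ref{sep} there is a
standard manifold $M^n$ containing $\Hy^{4j+1}/\Gamma$ as a totally geodesic
submanifold with trivial normal bundle. Restricting to this submanifold, we
see that $\theta_j(M)\neq 0$ in $H^{4j}(M;\F_q)$. The inequality
$N\geq 2n-1+2j$ now follows from Theorem \ref{obst}.

The real Pontryagin classes of a manifold of constant curvature vanish. Hence,
for a fixed closed hyperbolic manifold, $\theta_j$ is the reduction of an
integral class of finite order, and it is nonzero modulo only finitely many
primes. Letting $q$ vary, we obtain infinitely many examples.\qed

\begin{remark}{\em
No larger value of $j$ can occur for a closed orientable hyperbolic
$n$-manifold, because its integral cohomology in degree $n$ is torsion free.
Thus Theorem \ref{main} gives the best bound that Theorem \ref{obst} can
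provide for these manifolds. By Sullivan's theorem the obstruction disappears
in a finite cover, and we do not know whether some finite cover of each of our
examples can be isometrically immersed in $\R^{2n}$.}
\end{remark}

\end{document}
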